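\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand\Pr{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\cD{\mathcal D}
\newcommand\cL{\mathcal L}
\newcommand\La{\Lambda}
\newcommand\blk{\mathrm b}
\newcommand\wht{\mathrm w}
\newcommand\dd{\,\mathrm d}
\newcommand\dist{\operatorname{dist}}
\newcommand\one{\mathbf 1}

\begin{document}
\title{Discontinuous phase transitions on symmetric polygon configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The phase transition of the planar $q$-state Potts model is expected to be
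discontinuous for every $q>4$, whatever the lattice. The existing proofs need
either a large value of $q$ or an exactly solvable model. Here we prove
discontinuity for the random-cluster model with any real $q>4$ on every
periodic planar graph with the symmetries of the square. This follows from a
general result about positively associated loop models on periodic polygon
configurations: if the loop weight exceeds $2$, and there are two axes of
symmetry that are neither parallel nor perpendicular, then
Russo--Seymour--Welsh estimates cannot hold uniformly in the boundary
conditions. Another consequence is exponential decay in the loop $O(n)$ model
for all $n>2$ and $x\le 1/\sqrt n$. The main ingredients are a rigidity lemma
for covariances that are reflection positive in two directions, and a coupling
showing that the number of loops around a point hardly depends on the
boundary conditions.
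\end{abstract}

\tableofcontents

\section{Introduction}

In 1973 Baxter~\cite{Baxter} calculated the latent heat of the $q$-state Potts
model on the square lattice, and found it to be zero for $q\le4$ and positive
for $q>4$. The triangular and hexagonal lattices gave the same
answer~\cite{BTA}, and it has long been believed that the number $4$ is a
feature of the plane, not of any particular lattice. For large $q$,
discontinuity was proved in 1982 by Koteck\'y and Shlosman~\cite{KS}; see
also~\cite{LMMRS}. The exact threshold took much longer. On $\Z^2$, continuity
for $1\le q\le4$ is due to Duminil-Copin, Sidoravicius and Tassion~\cite{DST},
and discontinuity for $q>4$ to Duminil-Copin, Gagnebin, Harel, Manolescu and
Tassion~\cite{DGHMT}, who used the Bethe ansatz. Ray and Spinka~\cite{RS} and
Glazman and Peled~\cite{GP} later gave probabilistic proofs of discontinuity.
Using the star-triangle transformation, Duminil-Copin, Li and
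Manolescu~\cite{DLM} carried both results over to isoradial graphs.

All these arguments for $q$ close to $4$ depend on the special form of the
critical weights. Even the short proof in~\cite{RS} uses the fact that the
six-vertex model attached to the self-dual point of $\Z^2$ is unchanged when
all arrows are reversed. On a general lattice there is no such symmetry, and
the critical point is not even known. As far as we are aware, outside the
exactly solvable models discontinuity has been proved only for large $q$.

The same question arises for the polygon configurations of Scullard and
Ziff~\cite{ZS}, in which one interaction may involve several vertices. For
percolation, the case $q=1$, Bollob\'as and Riordan~\cite{BR} proved that
self-dual models of this type are critical. They conjectured that the crossing
probabilities of rectangles stay away from $0$ and $1$ at the self-dual point,
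and left open what happens in the random-cluster and Potts versions introduced
by Chayes and Lei~\cite{CL} and Wu~\cite{Wu}. Chayes and Lei discuss which
value of $q$ should separate the continuous transitions from the discontinuous
ones in these models.

In this paper we show that the obstruction at $q=4$ has nothing to do with
solvability or self-duality: reflection symmetry and positive association are
enough. Precise statements are in the next section; here are three special
cases.

\begin{example}\label{ex48}
Tile the plane by regular octagons and squares, and put the ferromagnetic
five-state Potts model on the vertices. No formula for the critical
temperature is known. We shall prove that at this temperature the spontaneous
magnetization is positive, while correlations under free boundary conditions
decay exponentially. The same holds for any larger number of states, and on
any periodic planar graph with the symmetries of the square.
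\end{example}

\begin{example}\label{exOn}
In the loop $O(n)$ model on the hexagonal lattice, a set of disjoint cycles
receives a factor $n$ for each cycle and $x$ for each edge. Following
Nienhuis~\cite{Nienhuis}, one expects macroscopic loops to be possible only
for $n\le2$. Duminil-Copin, Glazman, Peled and Spinka~\cite{DGPS} proved that
they occur for $n=2$ and $x=1/\sqrt2$. We shall prove exponential decay for
every $n>2$ and $x\le1/\sqrt n$. This was known for large $n$~\cite{DPSS}, and
for $x<1/\sqrt3+\varepsilon(n)$~\cite{GM}, so the new cases have $2<n<3$; they
come arbitrarily close to the point $(2,1/\sqrt2)$.
\end{example}

\begin{example}\label{extri}
Take the random-cluster model with $q>4$ on the kagome lattice or the martini
lattice, or on the triangular lattice with ferromagnetic three-site
interactions in alternate triangles. We shall prove that there is no value of
the parameter at which Russo--Seymour--Welsh estimates hold uniformly in the
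boundary conditions.
\end{example}

The conclusion in Example~\ref{extri} is weaker than that in
Example~\ref{ex48}. To pass from the failure of these estimates to
discontinuity we use a dichotomy of Duminil-Copin and Tassion~\cite{DT}, in a
form that assumes the symmetries of the square, and we do not prove its
hexagonal analogue. Nor do we treat lattices without reflections, or the
conjectures of~\cite{BR} for $q=1$.

The proof runs as follows. As in Baxter, Kelland and Wu~\cite{BKW}, give the
loops independent signs, and regard them as the contour lines of a height
function. When the loop weight exceeds $2$ the signs are biased, and, as
in~\cite{RS}, it is the bias that leads to a contradiction. Suppose that there
are loops at all scales. The height function is reflection positive in each
axis of symmetry, and we show that two such axes force its conditional mean,
given one side of an axis, to be nearly harmonic on the other side at most
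large scales. On the other hand, with probability bounded away from zero a
long loop runs just behind the axis. The bias then makes the conditional mean
grow like the logarithm of the distance from the axis, which is not harmonic.

Reflection positivity is a classical tool~\cite{FILS}. Aizenman and
Duminil-Copin~\cite{AD} used the spectral representations in several
directions together, for the Ising model. The idea of deriving harmonicity of
height correlations from a spectral representation is due to Duminil-Copin,
Kozlowski, Lammers and Manolescu~\cite{DKLM}, who combined it with the
rotational invariance of the solvable six-vertex model. Here rotational
invariance is not available as an input; for the covariance, it comes out of
the argument.

Section~\ref{sec_model} contains the definitions and results. The analytic
part of the proof is in Section~\ref{sec_rigid}, and the estimates on nested
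loops are in Section~\ref{sec_nest}. We put these together in
Section~\ref{sec_heights}, and deduce discontinuity and exponential decay in
Section~\ref{sec_deduce}. Section~\ref{sec_other} discusses the remaining
cases.

\section{The model and results}\label{sec_model}

As in~\cite{BR}, we describe a polygon configuration by a cubic map with faces
of three colours, although we do not ask for the colouring to be proper.

A \emph{coloured map} is a connected, locally finite, $3$-regular plane graph
$\Gamma$ with piecewise-linear edges, each face of which is bounded by a cycle
and is black, white or grey. We require that no two black faces, and no two
white faces, share an edge, and that $\Gamma$ and its colours are invariant
under a lattice $\cL$ of translations. The black and white faces are said to
be \emph{frozen}.

A \emph{configuration} $\sigma$ makes each grey face black or white. We write
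$\sigma\le\sigma'$ if every face that is black in $\sigma$ is black in
$\sigma'$. As $\Gamma$ is cubic, the edges separating black from white form
disjoint cycles and two-way infinite paths. We consider only configurations
with no infinite paths, and call the cycles \emph{loops}. The two constant
configurations $\blk$ and $\wht$ have no infinite paths, and none are created
by changing finitely many faces.

A \emph{loop model} consists of a coloured map, a \emph{loop weight} $n>0$,
and $\cL$-invariant weights $x_e>0$ and $y_F>0$ for the edges and the grey
faces. Given a finite set $\La$ of grey faces and a configuration $\tau$,
define a probability measure on the configurations that agree with $\tau$
outside $\La$ by
\begin{equation}\label{weight}
 \Pr_\La^\tau(\sigma)=\frac1Z\, n^{\ell(\sigma)}\prod_e x_e\prod_F y_F .
\end{equation}
Here $\ell(\sigma)$ is the number of loops meeting a face in $\La$, the first
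product is over the edges of loops that border a face in $\La$, and the second
is over the black faces in $\La$. If $\La'\subset\La$, then conditioning on
the colours outside $\La'$ turns $\Pr_\La^\tau$ into $\Pr_{\La'}^\sigma$.

The model is \emph{monotone} if each $\Pr_\La^\tau$ satisfies the FKG lattice
condition
\[
 \Pr_\La^\tau(\sigma\vee\sigma')\,\Pr_\La^\tau(\sigma\wedge\sigma')
 \ge \Pr_\La^\tau(\sigma)\,\Pr_\La^\tau(\sigma').
\]
In this case increasing events are positively correlated, and $\Pr_\La^\tau$
is stochastically increasing in $\tau$; see~\cite[Chapter 2]{Grimmett}. (For
the second statement, note that recolouring $\tau$ sufficiently far away does
not change the law on $\La$.)

A \emph{mirror} is a line, containing no vertex of $\Gamma$, such that
reflection in it preserves $\Gamma$, the colours and the weights. Two lines
are \emph{oblique} if they are neither parallel nor perpendicular.

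A \emph{black circuit} is a simple closed polygonal curve in the interior of
the union of the black faces, and similarly for white. Thus a circuit never
meets a loop. We write $B(z,r)$ for the open disc with centre $z$ and radius
$r$.

\begin{definition}\label{cpdef}
A loop model has the \emph{circuit property} if there are $K>1$, $c_0>0$ and
$r_0$ for which the following holds. Let $z\in\RR^2$ and $r\ge r_0$, and let
$\La$ contain all grey faces meeting $B(z,Kr)$. Then for every $\tau$ and for
each of the two colours, with $\Pr_\La^\tau$-probability at least $c_0$ there
is a circuit of that colour in $B(z,Kr)$ surrounding $B(z,r)$.
\end{definition}

This is the usual Russo--Seymour--Welsh property, with uniformity in the
boundary conditions. Everything in the paper rests on the following result.

\begin{theorem}\label{main}
A monotone loop model with $n>2$ and two oblique mirrors does not have the
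circuit property.
\end{theorem}

Our first family of examples comes from the plane hyperlattices of~\cite{BR},
which include all connected periodic plane graphs. These are the coloured maps
in which adjacent faces always have different colours: the black faces are the
vertices, the grey faces are the hyperedges, and the white faces are the dual
vertices. Call a hyperedge \emph{open} if it is black in $\sigma$; an open
hyperedge connects all its vertices. Given $q\ge1$ and periodic weights
$v_e>0$, the \emph{random-cluster model} gives $\sigma$ the weight
\[
 q^{k(\sigma)}\prod_{e\text{ open}}v_e,
\]
where $k(\sigma)$ is the number of open clusters. For integer $q$ this
represents the Potts model with a factor $1+v_e$ for each hyperedge whose
spins are all equal. On a graph, with $v_e=p/(1-p)$, it is the usual
random-cluster model with edge probability $p$.

By Euler's formula, $\ell(\sigma)$ differs by a constant from
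$2k(\sigma)+\sum_{e\text{ open}}(|e|-1)$, where $|e|$ is the number of
vertices of $e$, counted with multiplicity. So we have a loop model with
$n=\sqrt q$, all edge weights $1$, and face weights $v_en^{1-|e|}$. It is
monotone because $k$ is supermodular. The boundary conditions $\blk$ and
$\wht$ are the wired and free ones. The map may be drawn so as to keep the
symmetries of the hyperlattice. No reflection that preserves the colours can
fix a vertex of $\Gamma$, since three different colours meet there. Hence
every axis of symmetry is a mirror, and Theorem~\ref{main} has the following
special case, which covers Example~\ref{extri}.

\begin{corollary}\label{hyper}
If a weighted plane hyperlattice has two oblique axes of symmetry, and $q>4$,
then its random-cluster model does not have the circuit property.\qed
\end{corollary}

Say that a plane graph has \emph{the symmetries of the square} if it is
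invariant under the translations in $\Z^2$, rotation through $\pi/2$ about the
origin, and reflection in the axes. We write $\phi^0_{p,q}$ and $\phi^1_{p,q}$
for the free and wired random-cluster measures on the whole graph, and $p_c$
for the critical edge probability.

\begin{theorem}\label{disc}
Let $G$ be a connected, locally finite plane graph with the symmetries of the
square, and let $q>4$. Under $\phi^1_{p_c,q}$ there is almost surely an
infinite open cluster. Under $\phi^0_{p_c,q}$, the probability that the open
cluster of a given vertex has diameter at least $k$ decays exponentially
in~$k$.
\end{theorem}

The statements about the Potts model in Example~\ref{ex48} follow by the usual
coupling with the random-cluster model~\cite{Grimmett}.

For the second family of examples, let $\Gamma$ be the hexagonal lattice with
all faces grey, and take $x_e=x$ and $y_F=1$. The loops then form the loop
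$O(n)$ model.

\begin{theorem}\label{On}
Let $n>2$ and $0<x\le1/\sqrt n$. In the loop $O(n)$ model on the hexagonal
lattice, the probability that the origin is surrounded by a loop of diameter
at least $k$ decays exponentially in $k$.
\end{theorem}

\section{A rigidity lemma for two mirrors}\label{sec_rigid}

Let $\cD$ be the space of smooth, compactly supported functions
$f:\RR^2\to\RR$ with $\int f=0$. For $s>0$ put $f_s(z)=s^{-2}f(z/s)$, and
write $\hat f$ for the Fourier transform of $f$. The lemma below says that a
scale-invariant covariance which is reflection positive in two oblique lines
is that of the Gaussian free field.

\begin{lemma}\label{rigid}
Let $Q$ be a symmetric, positive semi-definite bilinear form on $\cD$ with the
following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item There is a $C$ such that $Q(f,f)\le Cs^4\|f\|_\infty^2$ whenever $f$ is
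supported in a disc of radius $s$.
\item $Q$ is invariant under translations, and under the maps $f\mapsto f_s$.
\item There are two oblique lines through the origin such that, if $\theta$ is
the reflection in either of them, then $Q$ is invariant under $\theta$, and
$Q(f,f\circ\theta)\ge0$ whenever $f$ is supported strictly on one side of the
line.
\end{enumerate}
Then $Q(f,g)$ is a constant multiple of
$\int\hat f(k)\overline{\hat g(k)}\,|k|^{-2}\dd k$. In particular,
$Q(\Delta\varphi,\Delta\psi)=0$ whenever $\varphi$ and $\psi$ are smooth
functions with disjoint compact supports.
\end{lemma}

\begin{proof}
We start with the spectral measure of $Q$. For $f\in\cD$, the function
$a\mapsto Q(f,f(\cdot-a))$ is continuous and positive definite, so it is the
Fourier transform of a finite measure $M_f$. For any smooth, compactly
supported $g$ we have $M_{f*g}=|\hat g|^2M_f$. Hence
$|\hat g|^2M_f=|\hat f|^2M_g$ for $f,g\in\cD$, and there is a unique locally
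finite measure $M$ on $\RR^2\setminus\{0\}$ such that $M_f=|\hat f|^2M$ away
from the origin, for all $f\in\cD$.

There is no atom at the origin. Indeed, let $\chi$ be a bump function with
integral $1$. Since $\int f=0$, we have $\|f*\chi_s\|_\infty=O(s^{-3})$ as
$s\to\infty$, so (i) gives
$M_f(\{0\})\le Q(f*\chi_s,f*\chi_s)=O(s^{-2})$. Therefore
\[
 Q(f,g)=\int\hat f\,\overline{\hat g}\dd M .
\]
By (ii), $M$ is invariant under dilations. In polar coordinates $(|k|,\alpha)$
it is thus the product of $\dd|k|/|k|$ and a finite measure $\nu$, which has
period $\pi$. We must show that $\nu$ is uniform.

Choose coordinates in which the first line is $x=0$, and measure $\alpha$ from
the $k_1$-axis. Let $\tilde\nu$ be the image of the restriction of $\nu$ to
$(0,\pi)$ under $\alpha\mapsto t=\cot\alpha$. This is a finite measure on
$\RR$, and it is even, as $Q$ is invariant under $\theta$. Apply (iii) to
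$f(x,y)=u(x)w(y)$, where $u$ is supported in $(0,\infty)$ and $\int w=0$. As
$\hat w(0)=0$, the line $k_2=0$ makes no contribution, and we obtain
\[
 \int_0^\infty|\hat w(\kappa)|^2J(\kappa)\frac{\dd\kappa}{\kappa}\ge0,
 \qquad\text{where}\quad
 J(\kappa)=\int\hat u(\kappa t)^2\,\tilde\nu(\mathrm dt).
\]
The function $J$ is real, bounded and continuous. Take $w$ to be the
derivative of $\chi(y/s)\sin y$, with $\chi$ now a bump function on $\RR$, and
let $s\to\infty$. After normalization the measure
$|\hat w(\kappa)|^2\dd\kappa/\kappa$ concentrates at $1$, so $J(1)\ge0$. In
terms of the Fourier transform $V$ of $\tilde\nu$, this says that
\[
 \iint u(s)u(s')V(s+s')\dd s\dd s'\ge0
\]
for all smooth $u$ with compact support in $(0,\infty)$.

By the theorem of Bernstein and Widder~\cite{Widder}, a continuous function on
$(0,\infty)$ with this property is the two-sided Laplace transform of a
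positive measure $\gamma$. Since $V$ is bounded, continuous and even, $\gamma$
is a finite measure on $[0,\infty)$, and
$V(s)=\int e^{-v|s|}\gamma(\mathrm dv)$ for all real $s$. In other words,
apart from a possible atom at $0$, the measure $\tilde\nu$ is a mixture of
centred Cauchy distributions. Returning to the variable $\alpha$, we find that
away from the multiples of $\pi/2$ the measure $\nu$ has density
\begin{equation}\label{density}
 p(\alpha)=\frac1\pi\int_{(0,\infty)}
 \frac{v}{v^2\sin^2\alpha+\cos^2\alpha}\,\gamma(\mathrm dv).
\end{equation}

With $r=(v-1)/(v+1)$, the integrand in \eqref{density} is equal to
\[
 \frac1{1-re^{2i\alpha}}+\frac1{1-re^{-2i\alpha}}-1 .
\]
For real $r$ and complex $\alpha$ we have
$|1-re^{\pm2i\alpha}|\ge|\sin(2\operatorname{Re}\alpha)|$. So $p$ extends to a
holomorphic function on the set where $\sin(2\operatorname{Re}\alpha)\ne0$,
bounded in modulus by a constant times $1/|\sin(2\operatorname{Re}\alpha)|$.

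The second line gives the same conclusion with $\alpha-\beta$ in place of
$\alpha$, where $\beta$ is not a multiple of $\pi/2$. The two exceptional sets
are disjoint, so $\nu$ has no atoms. The two extensions agree wherever both
are defined, since each component of this set is a vertical strip, and they
agree on its intersection with the real axis. Together they form a bounded
entire function, which is constant by Liouville's theorem. Thus $\nu$ is
uniform.

Finally, $Q(\Delta\varphi,\Delta\psi)$ is now a multiple of
$\int\nabla\varphi\cdot\nabla\psi$, which gives the last statement.
\end{proof}

\section{Circuits and nested loops}\label{sec_nest}

Throughout this section we fix a monotone loop model with the circuit
property. Neither the value of $n$ nor the mirrors will play any part. The
hypotheses are symmetric in black and white, so we often state a result for
one colour only.

The letters $c$ and $C$ stand for positive constants that may change from line
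to line. These, and the constants implicit in $O(1)$, depend only on the model
unless we indicate otherwise. Let $d\ge1$ be an upper bound for the diameters
of the faces and for the distance from any point to $\cL$. We call $r$
\emph{large} if $r\ge r_1=100(d+Kr_0)$. When we count the loops surrounding a
point, we assume that the point is not on $\Gamma$.

\subsection{Building circuits}

\begin{lemma}\label{corridor}
For each $a\ge1$ there is a $c(a)>0$ with the following property. Let
$r\ge Kr_0$, let $I$ be a path or closed curve of length at most $ar$, and let
$U$ be its open $r$-neighbourhood. Suppose that every grey face meeting $U$ is
either in $\La$ or black in $\tau$. Then with $\Pr_\La^\tau$-probability at
least $c(a)$ there is a black circuit in $U$ surrounding $I$.
\end{lemma}

\begin{proof}
Add to $\La$ the grey faces meeting $U$. The original measure is recovered by
conditioning the new faces to be black, which only helps, so we may assume
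that $\La$ contains all of them. Cover $I$ by at most $2Ka+2$ discs
$B(z_i,r/K)$ with centres on $I$. By the circuit property and positive
correlation, with probability at least $c_0^{2Ka+2}$ each of these discs is
surrounded by a black circuit in $B(z_i,r)$. We may take the circuits to be in
general position. The union of their interiors is connected and contains $I$,
and its outer boundary is the required circuit.
\end{proof}

Write $A(z,r)$ for the open annulus with centre $z$ and radii $r$ and $2r$,
where $r$ is large. A circuit or loop \emph{in} the annulus will always mean
one that surrounds the hole. Taking $I$ to be a circle, we see that under the
hypothesis of Lemma~\ref{corridor} on the faces meeting $A(z,r)$,
\begin{equation}\label{annc}
 \Pr_\La^\tau\bigl(\text{there is a black circuit in }A(z,r)\bigr)\ge c .
\end{equation}
If all grey faces meeting $A(z,r)$ are in $\La$, then we may ask first for a
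black circuit near the circle of radius $5r/4$, and then for a white one near
the circle of radius $7r/4$. Between the two there must be a loop. Hence in
this case, for every $\tau$,
\begin{equation}\label{annl}
 \Pr_\La^\tau\bigl(\text{there is a loop in }A(z,r)\bigr)\ge c .
\end{equation}

By monotonicity, as $\La$ increases to the set of all grey faces,
$\Pr_\La^\blk$ converges to a measure $\Pr$ that has all the symmetries of the
model. Apply \eqref{annc} in a sequence of separated annuli. This shows that,
with probability tending to $1$ as $s\to\infty$, uniformly in all $\La$
containing the faces near $B(0,s)$, a given bounded set is surrounded by a
circuit in $B(0,s)$. Such a circuit confines the loops that meet the set. It
follows that $\Pr$-almost surely there are no infinite paths, that the joint
law of the loops meeting any bounded set converges, and that the conditional
law under $\Pr$ of the faces in a finite set $\La$, given the others, is
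$\Pr_\La^\sigma$.

\subsection{How the nesting varies}

Let $L$ be a loop of some configuration. The faces that border $L$ on the
inside all have the same colour, which we regard as part of the data of $L$
and call its \emph{inner colour}. Let $\La(L)$ be the set of grey faces inside
$L$ that do not border it. Let $\Pr_L$ be $\Pr_{\La(L)}^\blk$ or
$\Pr_{\La(L)}^\wht$, according to the inner colour.

We shall make constant use of the following \emph{Markov property}. If the
faces bordering $L$ on the inside all have the inner colour in $\tau$, then
$\Pr_{\La(L)}^\tau$ and $\Pr_L$ give the same law to the faces in $\La(L)$, and
to the loops strictly inside $L$. To see this, note that an edge inside $L$
with an end on $L$ lies between two faces that border $L$, so it belongs to no
loop. Thus the weight \eqref{weight} splits into a factor from the inside and
a factor from the rest. The same applies with inside and outside exchanged:
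once the faces bordering $L$ on the outside are known to have a common colour,
we may give that colour to all grey faces inside $L$ without affecting the law
of the faces and loops outside.

For a point $z$ inside $L$, let $e(L,z)$ be the expected number of loops
surrounding $z$ under $\Pr_L$; all these loops lie strictly inside $L$. Our
aim is to show that, up to a bounded error, $e(L,z)$ depends only on the
distance from $z$ to $L$. The first step is to show that no boundary condition
produces much less nesting than a constant one.

\begin{lemma}\label{compare}
Let $z$ be inside $L$. For every $\tau$, the expected number of loops under
$\Pr_{\La(L)}^\tau$ that lie inside $L$ and surround $z$ is at least
$e(L,z)-1$.
\end{lemma}

\begin{proof}
Suppose that the inner colour of $L$ is black. We construct $\sigma$ with law
$\Pr_{\La(L)}^\tau$ and $\sigma'$ with law $\Pr_L$ together.

Every grey face outside $\La(L)$ belongs to the unbounded black component of
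$\sigma'$. Indeed, it can be joined to infinity by a path that runs through
the face itself and the exterior of $L$. Any white face on the way is frozen
and is bordered only by black faces, so the path can be diverted around it.

Reveal the faces of $\La(L)$ one at a time, in both configurations, always
choosing a face that borders the known part of the unbounded black component
of $\sigma'$. By monotonicity we can arrange at each step that
$\sigma\le\sigma'$ on the revealed faces. When there is no face left to
choose, the whole component is known. If it contains $z$, then no loop of
$\sigma'$ surrounds $z$.

Otherwise, the outermost loop $L'$ of $\sigma'$ surrounding $z$ is part of the
boundary of this component. The faces bordering $L'$ on the inside are frozen
or have been revealed. They are white in $\sigma'$, and hence in $\sigma$.
Moreover $\La(L')\subset\La(L)$, and no face of $\La(L')$ has been revealed.
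By the Markov property the two configurations have the same conditional law on
$\La(L')$, so we may take them to be equal there. Every loop of $\sigma'$
surrounding $z$, other than $L'$, is then a loop of $\sigma$.
\end{proof}

\begin{lemma}\label{geom}
For each $a\ge1$ there is a $c(a)>0$ such that, if $r\ge 2r_1$, the point $z$
is inside $L$, and $\dist(z,L)\le ar$, then for all $j\ge0$,
\[
 \Pr_L\bigl(\text{at least $j$ loops surround $z$ and are not contained in }
 B(z,r)\bigr)\le(1-c(a))^j .
\]
\end{lemma}

\begin{proof}
Suppose that the inner colour is black, so that every grey face is in $\La(L)$
or is black. Let $I$ be the segment from $z$ to a nearest point $w$ of $L$. By
Lemma~\ref{corridor}, \eqref{annc} and positive correlation, with probability
at least some $c(a)>0$ there are black circuits $C_1$ and $C_2$, where $C_1$
surrounds $I$ and lies within distance $r/4$ of it, and $C_2$ is in
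$A(z,r/2)$.

In this case, consider a loop surrounding $z$. It is nested with each of $C_1$
and $C_2$. It does not surround $w$, so it lies inside $C_1$. It therefore
does not surround $B(z,r/2)$, so it lies inside $C_2$, and hence in $B(z,r)$.
This proves the case $j=1$. The outermost loop $L'$ surrounding $z$ also
satisfies $\dist(z,L')\le ar$, so the general case follows by induction, using
the Markov property.
\end{proof}

Define
\[
 m(r)=\sup\bigl\{e(L,z): z\text{ is inside }L\text{ and }L\subset B(z,r)\bigr\},
\]
with $m(r)=0$ if there are no such pairs. This is a finite, increasing
function of $r\ge0$.

\begin{lemma}\label{nest}
The function $m$ has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item $m(2r)\le m(r)+C$ for all $r$.
\item If $r$ is large and $\La$ contains all grey faces meeting $B(z,r)$, then
under any $\Pr_\La^\tau$ the expected number of loops in $B(z,r)$ surrounding
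$z$ is at least $m(r)-C$.
\item $e(L,z)=m(\dist(z,L))+O(1)$ whenever $z$ is inside $L$.
\item $m(sr)\ge m(r)+c\log s-C$ for all large $r$ and all $s\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $r\ge2r_1$ and $\dist(z,L)\le2r$. By Lemma~\ref{geom}, the
expected number of loops surrounding $z$ and not contained in $B(z,r)$ is
$O(1)$. Conditioning on the outermost loop surrounding $z$ that \emph{is}
contained in $B(z,r)$, we obtain
\[
 e(L,z)\le m(r)+C .
\]
As $m(4r_1)$ is a constant, this gives (i) and the upper bound in (iii).

For (ii) we may assume that $m(r/2)>0$. Choose $z'$ and $L\subset B(z',r/2)$
with $e(L,z')\ge m(r/2)-1$. After a translation in $\cL$ we have
$|z-z'|\le d$, so $L\subset B(z,r)$ and at most $C$ loops separate $z$ from
$z'$. Condition on the faces outside $\La(L)$, and apply Lemma~\ref{compare}
and (i).

Write $\rho=\dist(z,L)$. If $\rho/2$ is large, then $\La(L)$ contains all grey
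faces meeting $B(z,\rho/2)$, so the lower bound in (iii) follows from (ii) and
(i). Otherwise it is trivial.

In (iv) we may take $s=2^j$ with $j\ge3$. By \eqref{annl}, some configuration
has a loop $L$ in $A(z,2^{j-1}r)$. Under $\Pr_L$, each of the annuli
$A(z,2^ir)$ with $0\le i\le j-3$ contains a loop with probability at least
$c$. Adding the loops counted in (ii) gives
$m(2^jr)\ge e(L,z)\ge c(j-2)+m(r)-C$.
\end{proof}

\section{Heights and mirrors}\label{sec_heights}

In this section we prove Theorem~\ref{main}. Suppose for a contradiction that
we have a monotone loop model with $n>2$, two oblique mirrors and the circuit
property. Place the origin where the mirrors meet, and choose coordinates in
which one of them is the line $x=0$.

\subsection{The height function}

Write $n=e^\lambda+e^{-\lambda}$ with $\lambda>0$. Given the configuration,
assign independent signs $\xi_L=\pm1$ to the loops, with probabilities
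$e^{\pm\lambda}/n$. We continue to write $\Pr$ and $\E$ for the resulting
measure and its expectation. Each sign has mean
\[
 \mu=\tanh\lambda>0 .
\]
The \emph{height function} $h$ is defined up to an additive constant by
\[
 h(z)-h(z')=\sum_L\xi_L\bigl(\one_L(z)-\one_L(z')\bigr),
\]
where $\one_L$ is the indicator of the inside of $L$; only finitely many terms
are non-zero. For a bounded, compactly supported $f$ with $\int f=0$, put
$h(f)=\int f(z)h(z)\dd z$.

\begin{lemma}\label{rp}
Let $\theta$ be the reflection in a mirror, let $f\in\cD$ be supported
strictly on one side of the mirror, and let $A$ be an event determined by the
colours of finitely many faces, each of which meets the other side. Then
\begin{equation}\label{rpineq}
 \bigl(\E[\one_A\,h(f)]\bigr)^2\le\Pr(A)\,\E[h(f)\,h(f\circ\theta)] .
\end{equation}
In particular, $\E[h(f)\,h(f\circ\theta)]\ge0$.
\end{lemma}

\begin{proof}
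The variables in \eqref{rpineq} are bounded, and depend only on the faces and
signed loops that meet a bounded set. So it suffices to prove the inequality
for $\Pr_\La^\blk$ with $\La$ invariant under $\theta$. We may ignore all
loops that miss a large disc, centred on the mirror, containing $\La$ and the
support of $f$; these loops are deterministic.

Orient each loop anticlockwise or clockwise according as its sign is $+1$ or
$-1$. The weight of an oriented configuration is given by \eqref{weight}, with
$n^{\ell(\sigma)}$ replaced by $\prod_Le^{\lambda\xi_L}$. The signed angles
through which $L$ turns add up to $2\pi\xi_L$. Hence we may instead give a
factor $e^{\lambda\beta/2\pi}$ to each turn through a signed angle $\beta$.
The weight is now a product of positive factors, each of which depends only on
the colours and orientations at one face, edge or vertex. The condition that
the orientations fit together is also a condition at each vertex.

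Let $\theta$ act on signed configurations by reflecting the colours and the
loops, each loop keeping its sign. On orientations, this means reflecting and
then reversing, so the angles of the turns and all the local factors are
preserved. Since the mirror contains no vertex, each face that meets it is
mapped to itself, and each edge that meets it crosses it once and is mapped to
itself with its ends exchanged. The colours of these faces and the
orientations of these edges are therefore fixed by $\theta$. Let $\mathcal G$
be the $\sigma$-field that they generate.

Given $\mathcal G$, the oriented configurations on the two sides are
independent, and each is distributed as the image of the other. The height
difference between two points on one side can be read off from the oriented
edges that cross a path between them on that side. Consequently, with
$X=\E[h(f)\mid\mathcal G]$, we have
\[
 \E[\one_A\,h(f)]=\E[\one_AX]
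 \qquad\text{and}\qquad
 \E[h(f)\,h(f\circ\theta)]=\E[X^2].
\]
Now \eqref{rpineq} is the Cauchy--Schwarz inequality. For the last statement,
take $A$ to be the whole space.
\end{proof}

\begin{lemma}\label{second}
If $f\in\cD$ is supported in a disc $B$ of large radius $R$, then
$\E[h(f)^2]\le CR^4\|f\|_\infty^2$.
\end{lemma}

\begin{proof}
For $z\in B$, let $H(z)$ be the sum of the signs of the loops that surround
$z$ and meet $B$, minus $\mu\,m(R)$. This differs from $h$ by a constant on
$B$, so $h(f)=\int fH$. It suffices to show that
\begin{equation}\label{cov}
 \bigl|\E[H(z)H(z')]\bigr|\le C\log^2(8R/s),\qquad s=|z-z'|,
\end{equation}
for distinct $z,z'\in B$, as the integral of the right-hand side over
$B\times B$ is $O(R^4)$.

Let $L_z$ be the outermost loop that surrounds $z$ and is contained in
$B(z,s/3)$. Put $e_z=e(L_z,z)$ and $\rho_z=\dist(z,L_z)$. Let $V_z$ be the sum
of the signs of the loops strictly inside $L_z$ that surround $z$, minus
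$\mu e_z$. If there is no such loop as $L_z$, put $e_z=\rho_z=V_z=0$. Set
$U_z=H(z)-V_z$, and make the same definitions for $z'$.

Condition on $L_z$, $L_{z'}$, their signs, and everything outside them. Then
$U_z$ and $U_{z'}$ are determined. By the Markov property, $V_z$ and $V_{z'}$
are independent with mean zero. Hence $\E[H(z)H(z')]=\E[U_zU_{z'}]$, and it is
enough to bound $\|U_z\|_2$ by $C\log(8R/s)$. We have
\[
 |U_z|\le N+1+|e_z-m(R)|,
\]
where $N$ is the number of loops that surround $z$, meet $B(z,2R)$, and are
not contained in $B(z,s/3)$.

Let $G(r)$ be the number of loops that surround $z$, meet $B(z,2r)$, and are
not contained in $B(z,r)$. If $r\ge2r_1$, then $\|G(r)\|_2\le C$: condition on
the outermost loop surrounding $z$ that meets $B(z,2r)$, and apply
Lemma~\ref{geom}. For smaller $r$ the variable $G(r)$ is bounded. Each loop
counted by $N$ is counted by $G(2^{-j}R)$ for some $j\ge0$ with
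$2^{-j}R\ge s/6$, so $\|N\|_2\le C\log(8R/s)$.

By parts (i) and (iii) of Lemma~\ref{nest},
\[
 |e_z-m(R)|\le C+C\log\bigl(R/\max\{\rho_z,r_1\}\bigr).
\]
A loop in any of the annuli $A(z,2^{-i}s/3)$, $1\le i\le j$, ensures that
$\rho_z\ge2^{-j}s/3$. Applying \eqref{annl} in every second annulus, we get
$\Pr(\rho_z<2^{-j}s/3)\le Ce^{-cj}$ as long as $2^{-j}s/3\ge r_1$. Thus
$\|e_z-m(R)\|_2\le C\log(8R/s)$, which completes the proof of \eqref{cov}.
\end{proof}

For $f,g\in\cD$ and $R\ge1$, define
\[
 Q_R(f,g)=\E[h(f_R)\,h(g_R)],
\]
noting that $h(f_R)=\int f(w)h(Rw)\dd w$.

\subsection{The effect of a barrier}

So far we have not used the fact that $\mu\ne0$. We now show that, because of
the bias, a long loop behind the mirror has an effect in front of it that is
not harmonic. Let $\theta$ be the reflection in the mirror $x=0$.

\begin{lemma}\label{barrier}
There is a smooth function $\varphi$ with compact support in $\{x>0\}$ such
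that $f=\Delta\varphi$ satisfies
\[
 \liminf_{R\to\infty}Q_R(f,f\circ\theta)>0 .
\]
\end{lemma}

\begin{proof}
Let $Y\ge4$ and $T\ge3(Y^2+2)$ be constants, to be chosen in that order, and
let $R\ge2r_1$. In this proof it is important that $c$, $C$ and the terms
$O(1)$ do not depend on $Y$, $T$ or $R$.

Let $I$ be the segment $\{-R\}\times[-TR,TR]$, and let $A$ be the event that
some loop surrounds $I$ and lies within distance $R/2$ of it. We have
\begin{equation}\label{PA}
 \Pr(A)\ge c(T)>0 .
\end{equation}
Indeed, by Lemma~\ref{corridor} we may ask for a black circuit within distance
$R/10$ of $I$, and then for a white circuit within distance $R/10$ of the
boundary of the $(3R/10)$-neighbourhood of $I$. Between these there is a loop.
Note that $A$ is determined by faces lying in $\{x<0\}$.

For a point $z$, let $N_+(z)$ be the number of loops that surround $z$ but not
$I$, and $N_-(z)$ the number that surround $I$ but not $z$. Up to an additive
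constant, $h(z)$ is the sum of the signs of the loops of the first kind, minus
the sum of the signs of those of the second kind. So for $f\in\cD$,
\begin{equation}\label{meanh}
 \E[h(f_R)\mid A]=\mu\int f(w)\,\E[N_+(Rw)-N_-(Rw)\mid A]\dd w .
\end{equation}
We claim that if $z=(x,y)$ with $R\le x\le(Y^2+1)R$ and $|y|\le TR$, then
\begin{equation}\label{profile}
 \E[N_+(z)\mid A]=m(x)+O(1)\qquad\text{and}\qquad\E[N_-(z)\mid A]=O(1).
\end{equation}
To prove this, let $z^*=(-R,y)\in I$, and put $\rho=|z-z^*|=x+R\le2x$.

The event $A$ does not depend on the faces meeting $B(z,x/2)$. So the lower
bound for $N_+(z)$ follows from parts (i) and (ii) of Lemma~\ref{nest}. For
the upper bound, let $L$ be the outermost loop counted by $N_+(z)$, if there
is one. On $A$, the loop $L$ is disjoint from a loop that surrounds $I$ but
not $z$, and it lies neither inside nor around that loop. Hence $I$ is outside
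$L$, and $\dist(z,L)\le\rho$. The event that $A$ holds and that this outermost
loop is a given $L$ is determined by the faces outside $\La(L)$. By the Markov
property and Lemma~\ref{nest}, the conditional mean of $N_+(z)$ is then
$1+e(L,z)\le m(x)+C$.

Turning to $N_-(z)$, let $L_0,L_1,\ldots$ be the loops surrounding $I$, listed
from the inside outwards. Whether $A$ holds is determined by $L_0$. Condition
on $L_i$ and on the faces inside it, and suppose that the faces bordering it
on the outside are black, say. By the Markov property, we may make all grey
faces inside $L_i$ black without changing $L_{i+1}$ or the law of the faces
outside. By \eqref{annc}, with conditional probability at least $c$ the
resulting configuration has a black circuit in $A(z,\rho)$. Since $I$ has
length $2TR>4\rho$, the loop $L_{i+1}$ does not fit inside this circuit. It
therefore lies outside it, and does not separate $z$ from $z^*$. Thus
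$L_{i+1}$ and all later loops surround $z$. It follows that, given $A$, the
variable $N_-(z)$ has a geometric tail, and \eqref{profile} is proved.

It remains to choose $\varphi$. Let $b\ge0$ be a smooth even function
supported in $[-1,1]$, with integral $1$. Put $\eta=(Y-2)/(Y^2-Y)\le1/Y$, and
let $a$ be the function that vanishes for $t\le1$ and satisfies
\[
 a''(t)=b(t-2)-(1+\eta)\,b(t-Y)+\eta\,b(t-Y^2).
\]
The choice of $\eta$ gives $\int a''(t)\dd t=\int t\,a''(t)\dd t=0$, so $a$ is
supported in $[1,Y^2+1]$. Set $\varphi(t,u)=T^{-1}a(t)\,b(u/T)$, so that
\[
 f(t,u)=\Delta\varphi(t,u)=T^{-1}a''(t)\,b(u/T)+T^{-3}a(t)\,b''(u/T).
\]
If $T$ is large enough in terms of $Y$, then $\|f\|_1\le5$. Since
$\int b''=0$, it follows from \eqref{meanh}, \eqref{profile} and
Lemma~\ref{nest} that
\begin{align*}
 \mu^{-1}\E[h(f_R)\mid A]&=\int a''(t)\,m(Rt)\dd t+O(1)\\
 &=m(2R)-m(YR)+\eta\bigl(m(Y^2R)-m(YR)\bigr)+O(1)\\
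 &\le-c\log Y+C\,Y^{-1}\log Y+C .
\end{align*}
As $\mu>0$, we can fix $Y$, and then $T$, so that $\E[h(f_R)\mid A]\le-1$ for
all $R\ge2r_1$. By Lemma~\ref{rp} and \eqref{PA},
\[
 Q_R(f,f\circ\theta)\ge\Pr(A)\,\bigl(\E[h(f_R)\mid A]\bigr)^2\ge c(T). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We do not know that $Q_R$ converges, so we average over the scale. By
Lemma~\ref{second}, if $f\in\cD$ is supported in a disc of radius $s$, then
\begin{equation}\label{QR}
 Q_R(f,f)\le Cs^4\|f\|_\infty^2\qquad\text{for all }R\ge r_1/s .
\end{equation}
Hence we may define
\[
 Q(f,g)=\lim_{N}\frac1{\log N}\int_1^NQ_R(f,g)\frac{\dd R}R,
\]
the limit being taken along a fixed non-principal ultrafilter on the positive
integers. This is a symmetric, positive semi-definite bilinear form on $\cD$.
We check the conditions of Lemma~\ref{rigid}.

Condition (i) follows from \eqref{QR}. Since $Q_R(f_s,g_s)=Q_{sR}(f,g)$, the
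form $Q$ is invariant under dilations. The form $Q_R$ is invariant under the
translations in $R^{-1}\cL$. Any translation is within $d/R$ of one of these,
and shifting $f$ by at most $d/R$ changes it by $O_f(1/R)$ in the uniform
norm. So \eqref{QR} shows that $Q$ is invariant under all translations, and
(ii) holds. Both mirrors pass through the origin, so each $Q_R$ satisfies
(iii), by Lemma~\ref{rp} and the symmetry of $\Pr$. Hence so does $Q$.

Let $\varphi$ and $f=\Delta\varphi$ be as in Lemma~\ref{barrier}. The supports
of $\varphi$ and $\varphi\circ\theta$ are disjoint, so Lemma~\ref{rigid} gives
$Q(f,f\circ\theta)=0$. But Lemma~\ref{barrier} gives $Q(f,f\circ\theta)>0$, a
contradiction.
\end{proof}

\section{From circuits to discontinuity}\label{sec_deduce}

To obtain Theorems~\ref{disc} and~\ref{On} we combine Theorem~\ref{main} with
two known dichotomies. Each of these says that if the circuit property fails,
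then it fails exponentially badly. The first is the main result of
Duminil-Copin and Tassion~\cite{DT}, stated at the critical point. Write
$S_k=[-k,k]^2$, let $H_k$ be the event that $S_k$ has an open horizontal
crossing, and let $\phi^0_S$ and $\phi^1_S$ be the free and wired measures on
the part of $G$ in a region $S$.

\begin{theorem}[\cite{DT}]\label{DTthm}
Let $G$ be a connected, locally finite plane graph with the symmetries of the
square, let $q\ge1$, and let $p=p_c$. Then one of the following holds.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\item For each $\rho>0$ there is a $c>0$ such that, for all sufficiently large
$k$ and any boundary conditions on $[-k,(\rho+1)k]\times[-k,2k]$, the
probability of an open horizontal crossing of $[0,\rho k]\times[0,k]$ lies
between $c$ and $1-c$.
\item There is a $c>0$ such that, for all sufficiently large $k$,
\[
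 \phi^0_{S_{2k}}(H_k)\le e^{-ck}\qquad\text{and}\qquad
 \phi^1_{S_{2k}}(H_k)\ge1-e^{-ck}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{disc}]
Suppose that (a) holds. Its lower bound for $\rho=10$ gives long open
crossings, and its upper bound for $\rho=1/10$ gives long dual-open crossings.
By symmetry and positive correlation, four crossings of the same type can be
combined into a circuit around a given disc. Thus the loop model has the
circuit property. The $x$-axis and the line $x=y$ are oblique axes of
symmetry, so this contradicts Corollary~\ref{hyper}. Hence (b) holds.

The passage from (b) to infinite volume is standard (compare~\cite{DST}), but
we include it for completeness. Fix a vertex $v$, and consider the free
measure in a large box $S$. The probability that the open cluster of $v$ is a
given subgraph $D$ is a product of two factors. The first is the probability
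that all edges joining a vertex of $D$ to a vertex outside $D$ are closed. The
second depends only on $D$. By monotonicity, the first factor can only
increase if $S$ is replaced by a smaller region that still contains $D$.

Let $d'$ be a large constant. Assign to each $D$ a translate $u+S_k$, with
$u\in\Z^2$, such that $D\subset u+S_{k-d'}$ and $k$ is as small as possible.
Then $D$ comes within distance $d'+2$ of two opposite sides of $u+S_k$. For
each $k$ there are $O(k^2)$ possibilities for $u$. By the previous paragraph,
the probability that the cluster of $v$ is assigned a given square $u+S_k$ is
at most the probability, under the free measure on $S\cap(u+S_{2k})$, that
$u+S_{k-d'}$ contains an open path coming this close to two opposite sides.

This last event is increasing, so we may now enlarge the region to
$u+S_{2k}$. There are $O(k^2)$ possibilities for the ends of the path, and
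opening a bounded number of edges near each end extends it to a crossing of
$u+S_k$. By finite energy, symmetry and (b), the probability is therefore
$O(k^2e^{-ck})$. Summing over $u$ and $k$, and letting $S$ increase to the
plane, we obtain exponential decay under $\phi^0_{p_c,q}$.

The same argument applies to the dual graph, using the second inequality in
(b), and shows that the diameters of dual-open clusters have exponential tails
under $\phi^1_{p_c,q}$. Almost surely, then, only finitely many dual-open
cycles surround the origin, and so there is an infinite open cluster.
\end{proof}

The second dichotomy is due to Duminil-Copin, Glazman, Peled and Spinka. In
its statement, $A_k$ is the annulus of edges of the hexagonal lattice between
the balls of radii $k$ and $2k$ about the origin in the dual lattice.

\begin{theorem}[\cite{DGPS}]\label{DGPSthm}
Let $n\ge1$ and $0<x\le1/\sqrt n$. The colouring of the faces in the loop
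$O(n)$ model satisfies the FKG lattice condition, the loops have a unique
Gibbs measure, and one of the following holds.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\item There is a $c>0$ such that, for all $k>1$ and any loop configuration
outside $A_k$, the conditional probability that $A_k$ contains a loop
surrounding the origin is at least $c$.
\item The largest diameter of a loop surrounding the origin has an exponential
tail.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{On}]
The model is monotone. A line through the centre of a hexagon and the
midpoints of two opposite edges is a mirror, and two such lines are oblique.

Suppose that (a) holds, and let $\La$ contain all faces that meet $A_k$ or lie
in its hole. Under $\Pr_\La^\tau$, condition on which edges outside $A_k$
belong to loops. Every completion to a loop configuration comes from exactly
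one colouring that agrees with $\tau$ outside $\La$, so the conditional law is
the one in (a). A loop has a black circuit just on one side of it, and a white
circuit just on the other. Hence the model has the circuit property. For $n>2$
this contradicts Theorem~\ref{main}, so (b) holds.
\end{proof}

\section{On other lattices}\label{sec_other}

The bound $n>2$ in Theorem~\ref{main} is best possible. The circuit property
holds at $n=2$ both for the critical random-cluster model on $\Z^2$ with
$q=4$~\cite{DST} and for the loop $O(2)$ model with $x=1/\sqrt2$~\cite{DGPS}.
In our argument, $n=2$ corresponds to fair signs, for which a barrier has no
effect on the mean height. When $n<2$ the signs have complex weights, and
Lemma~\ref{rp} is lost.

For the lattices in Example~\ref{extri}, the only missing step in a proof of
discontinuity is a version of Theorem~\ref{DTthm} for hexagonal symmetry. We
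expect the method of~\cite{DT} to provide this, but have not checked it.
Lattices without mirrors are another matter, since reflection positivity is
our only source of harmonicity. Any argument that covers them will have to use
periodicity in an essential way, because quenched random couplings remove the
latent heat in two dimensions~\cite{AW}. Nevertheless, we believe that the
mirrors are needed only for the proof.

\begin{conjecture}
No monotone loop model with $n>2$ has the circuit property.
\end{conjecture}

\end{document}
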